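# The full scaling limit of critical Ising interfaces in multiply connected domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that all interfaces and loops of the critical Ising model in a finitely connected planar domain converge jointly, as whole curves, and we identify the limit. The law of the interfaces is Lawler's multiple SLE₃ measure weighted by the square root of a theta constant of their complement. No boundary regularity is assumed. The main tool is an exact limit formula for cross-ratios of Ising partition functions.

## 1. Introduction

### 1.1 Setting

Let $\Omega$ be a bounded finitely connected domain with no one-point boundary component. Mark distinct prime ends $a_1,\dots,a_{2k}$, $k\ge0$, on arbitrary boundary components. Let $\Omega_\delta$ be uniformly bounded unions of faces of $\delta\mathbb Z^2$, bounded by disjoint simple loops, with as many holes as $\Omega$ and with marked outward edges $a_i^\delta$.

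We assume only Carathéodory convergence. Thus there are conformal maps $\varphi_\delta\to\varphi$ of $\Omega_\delta,\Omega$ onto converging circle domains, with $\varphi_\delta(a_i^\delta)\to\varphi(a_i)$. Distances near $\partial\Omega$ are measured after applying these maps, unless called Euclidean. Curves are compared uniformly up to reparametrization, and loop collections by the matching metric of [BH]. For uniformly approximated Jordan boundaries, this gives convergence of the curves in the plane.

A configuration $\omega$ consists of the marked edges and some edges of $\Omega_\delta$, and has even degree at every vertex of $\Omega_\delta$. Its weight is $x^{|\omega|}$, where $x=\sqrt2-1$. In any simply connected region, $\omega$ is the set of domain walls of critical Ising spins on faces. At vertices of degree four, pair north with east and south with west. This decomposes $\omega$ into interfaces $\gamma^\delta=(\gamma_1^\delta,\dots,\gamma_k^\delta)$ and a collection of loops $\mathcal L^\delta$.

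### 1.2 Previous results

Izyurov [Iz] proved that an *initial segment of one interface* converges to a Loewner evolution with a Pfaffian drift. He assumed straight boundaries near $a_2,\dots,a_{2k}$. Chelkak, Hongler and Izyurov [CHI] extended this description to plus, minus and free boundary arcs. Feng, Wu and Yang [FWY] obtained joint convergence of whole interfaces in an annulus whose marked points all lie on the outer boundary.

In simply connected domains, convergence is known for one interface [CDHKS], for several interfaces and their connection probabilities [BPW, PW, Ka], and for all loops [BH].

I know of no earlier global limit theorem in general finitely connected domains, nor of an explicit density for the limit there.

### 1.3 New results

Call a bounded open set $O$ *admissible* if $\hat{\mathbb C}\setminus O$ has finitely many components, none a point. Put
$$\theta(O)=\sum_h\exp\Big(-\frac\pi2\int_O|\nabla h|^2\Big).$$
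The sum runs over continuous $h$ that are harmonic in $O$, integer-valued off $O$, and zero at $\infty$. This is a conformally invariant Riemann theta constant. It equals $1$ if $O$ has no holes. Let $m_O(A,B)$ be the Brownian loop measure [LW] of the loops in $O$ that meet both $A$ and $B$.

We recall Lawler's measure $\mu_\Omega$ on systems $\gamma$ of disjoint crosscuts pairing the marked points [La, JL]. A *tube* is a subdomain cut out by finitely many crosscuts, Jordan in the circle picture, that agrees with $\Omega$ near two marked points. A *tube system* is a union $U=U_1\cup\dots\cup U_k$ of tubes with disjoint closures. On the set where $\gamma_j\subset U_j$ for all $j$,
$$\mu_\Omega(d\gamma)=e^{-m_\Omega(\gamma,\Omega\setminus U)/4}\prod_jH_{U_j}^{1/2}\,\mathrm{SLE}_3^{U_j}(d\gamma_j).\tag{1}$$
Here $H_{U_j}$ is the boundary Poisson kernel between the two marked points, in fixed local charts. The definition is consistent by the restriction property of SLE [LSW, LW]. For simply connected $\Omega$ and $k=1$, it gives $H_\Omega^{1/2}\,\mathrm{SLE}_3^\Omega$.

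**Theorem 1.** *The interfaces $\gamma^\delta$ converge jointly in law to the conformally invariant probability measure*
$$\mathcal Z^{-1}\,\theta(\Omega\setminus\gamma)^{1/2}\,\mu_\Omega(d\gamma),\qquad 0<\mathcal Z<\infty .$$

This has three immediate consequences.

- The probability of each connection pattern, and of each homotopy class, converges to its mass under this measure.
- Since $\theta\ge1$, Lawler's measure at $\kappa=3$ is finite for every $\Omega$ and every placement of marked points. See [La, JL, ArB] for earlier work on finiteness.
- In an annulus, a single interface joining the two boundary components converges to Lawler's normalized SLE₃. A single interface with both ends on one component does not. Its density is proportional to $(\sum_{n\in\mathbb Z} e^{-\pi^2n^2/p})^{1/2}$, where the doubly connected component of $\Omega\setminus\gamma$ is conformally $\{e^{-p}<|z|<1\}$.

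Suppose next that each boundary component has an even number of marked points. Prescribe boundary spins that change sign at these points. Colour $\Omega\setminus\gamma$ by signs that change across each curve and match the prescription on the outer boundary. Set $s_i(\gamma)=1$ if the colouring matches it on hole $i$, and $s_i(\gamma)=-1$ otherwise. For a set $I$ of holes, put $s_I=\prod_{i\in I}s_i$, and define $\theta_I$ by inserting $\prod_{i\in I}(-1)^{h(\text{hole }i)}$ into $\theta$.

**Theorem 2.** *With these fixed boundary spins, $\gamma^\delta$ converges to the probability measure proportional to*
$$\sum_Is_I(\gamma)\,\theta_I(\Omega\setminus\gamma)^{1/2}\,\mu_\Omega(d\gamma).$$

Let $\mu_O^\circ$ be Zhan's conformally invariant SLE₃ loop measure in $O$ [Zh].

**Theorem 3.** *In the setting of Theorem 1, $(\gamma^\delta,\mathcal L^\delta)$ converges to a conformally invariant limit $(\gamma,\mathcal L)$. Given $\gamma$, the law of $\mathcal L$ is determined by its factorial moment measures, which are*
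$$c^n\Big(\frac{\theta(O_n)}{\theta(O_0)}\Big)^{1/2}\mu^\circ_{O_0}(d\ell_1)\cdots\mu^\circ_{O_{n-1}}(d\ell_n),\qquad O_j=\Omega\setminus(\gamma\cup\ell_1\cup\dots\cup\ell_j).$$
*The constant $c$ depends only on the normalization of $\mu^\circ$.*

These results rest on a formula for partition functions. For a finite edge set $E$, let $Z(E)=\sum x^{|\omega|}$, summed over even subgraphs. For $A\subset E'\subset E$, put
$$R(A;E',E)=\frac{Z(E'\setminus A)\,Z(E)}{Z(E')\,Z(E\setminus A)}.$$
Say that uniformly bounded edge sets $O_\delta$ *approximate* an admissible set $O$ if:

- each compact subset of $O$ eventually has all its edges in $O_\delta$;
- each point of $\partial O$ is a limit of missing edges;
- the missing edges form as many dual clusters as $\hat{\mathbb C}\setminus O$ has components;
- compact subsets of different components of $O$ are eventually not connected in $O_\delta$.

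**Theorem 4.** *Let $O'\subset O$ be admissible, and let $A\subset O'$ be a finite union of disjoint nondegenerate continua. Suppose that $A_\delta\to A$ in the Hausdorff metric, that $O_\delta'\subset O_\delta$, and that $O_\delta,\,O'_\delta,\,O_\delta\setminus A_\delta,\,O'_\delta\setminus A_\delta$ approximate the corresponding open sets. Then*
$$R(A_\delta;O'_\delta,O_\delta)\to\varrho(A;O',O):=e^{m_O(A,O\setminus O')/4}\Big(\frac{\theta(O'\setminus A)\,\theta(O)}{\theta(O')\,\theta(O\setminus A)}\Big)^{1/2}.$$

This is the formula predicted by bosonization [AMV]. The role of such ratios in conformal restriction for Ising loops was pointed out in [Be]. We do not treat free boundary arcs or interfaces ending at interior points.

## 2. Proof of Theorem 4

### 2.1 Inputs

If the oriented edge $e'$ continues $e$ with turning angle $\alpha\in\{0,\pm\pi/2\}$, put $T(e,e')=xe^{i\alpha/2}$. All other entries of $T$ are zero. With $K=1-T$, the Kac–Ward formula says that $\det K=Z(E)^2$. The matrix $G=K^{-1}$ is the two-point fermionic observable [Li1, CCK].

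Let $S,L$ be the Szegő and Garabedian kernels of a finitely connected domain. The functions $S(z,w)$ and $L(z,w)-\frac1{2\pi(z-w)}$ are holomorphic in $z$. On the boundary, $\overline S=nL$, where $n$ is the outer unit normal. The kernel $L$ is antisymmetric. Both kernels transform as half-differentials, which defines them for rough boundaries. They are continuous under Carathéodory convergence with fixed connectivity.

**Convergence of fermions** ([CHI, Theorem 1.2], in Kac–Ward notation). Let $O_\delta$ approximate $O$. Let $e,e'$ have directions $d,d'\in\{\pm1,\pm i\}$ and midpoints $z\ne w$ in one component of $O$. Then, locally uniformly,
$$\delta^{-1}G(e,e')\to\tfrac12\big(S-d'L-\bar d\,\overline L+\bar dd'\,\overline S\big)(z,w).\tag{2}$$

In this notation, the limit is the solution $u+\bar dv$ of the usual Riemann problem. The functions $u,\bar v$ are holomorphic, $v=-nu$ on the boundary, and the poles are $u\sim-d'/(4\pi(z-w))$ and $\bar v\sim-1/(4\pi(z-w))$. Parts of $O_\delta$ that are disconnected from the bulk, or attached through a cut vertex, do not affect $G$. Removing them leaves a lattice domain as in §1.1.

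**The Hejhal–Fay identity** ([He]; the two-fermion case of [BIVW, Theorem 1.1]). Let $g\sim-\frac1{2\pi}\log|z-w|$ be the Dirichlet Green function. Let $\langle\cdot\rangle$ be the average over $h$ with the weights defining $\theta$. Then
$$(2\pi L(z,w))^2=-4\pi\,\partial_z\partial_wg(z,w)-4\pi^2\langle\partial h(z)\,\partial h(w)\rangle.\tag{3}$$

### 2.2 Reduction to one contour

Both $R$ and $\varrho$ are multiplicative when $A$ is removed in stages, and when $O$ is reduced to $O'$ in stages. We may therefore assume that $A$ is connected, and that the lattice sets $O_\delta,O'_\delta$ differ in only one component of $\hat{\mathbb C}\setminus A$. In that component, choose an analytic Jordan curve $\Gamma\subset O'$ close to $A$. It separates the two modifications.

The four open sets now have the form $Y_j\setminus X_i$, with $i,j\in\{0,1\}$. Here $X_0\subset X_1$ are compact sets inside $\Gamma$, and $Y_0\supset Y_1$ contain $\Gamma$ and its interior. Write $K_{ij},G_{ij}$ for the corresponding lattice matrices. We must prove
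$$\frac{\det K_{11}\det K_{00}}{\det K_{10}\det K_{01}}\to\frac{\Psi(X_1)}{\Psi(X_0)},\qquad\Psi(X):=e^{M(X)/2}\,\frac{\theta(Y_1\setminus X)}{\theta(Y_0\setminus X)},\tag{4}$$
where $M(X)=m_{Y_0}(X,Y_0\setminus Y_1)$.

### 2.3 An exact lattice identity

Extend each matrix $T$ by zero to the largest of the four edge sets, and write $K=K_{00}$, $G=G_{00}$. The perturbations $P=K_{10}-K$ and $P'=K_{01}-K$ are supported inside and outside $\Gamma$ respectively. They avoid a thin annulus $\mathbb A\supset\Gamma$, and $K_{11}=K+P+P'$.

Put $\tau=P-PG_{10}P$ and $\tau'=P'-P'G_{01}P'$. The resolvent identity gives
$$G_{10}P=G\tau,\qquad G_{10}-G=-G\tau G,$$
and likewise for $P'$. Since $1+GP+GP'=(1+GP)(1+GP')-GPGP'$, the left side of (4) equals $\det(1-G\tau G\tau')$.

Let $\chi_1,\chi_2$ be smooth cutoffs, equal to $1$ on the inner side of $\mathbb A$ and to $0$ on the outer side. Choose their gradients with disjoint compact supports in $\mathbb A$. Evaluate them at edge midpoints and put $J_l=K\chi_l-\chi_lK$. Then $GJ_lG=\chi_lG-G\chi_l$, so
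$$\tau GJ_1G\tau'=\tau G\tau',\qquad\tau'GJ_2G\tau=-\tau'G\tau.$$
Using $\det(1+AB)=\det(1+BA)$, we conclude that the left side of (4) equals
$$\det\big(1+(G_{10}-G)J_1(G_{01}-G)J_2\big).\tag{5}$$
This involves only entries to which (2) applies.

### 2.4 The limiting determinant

Restrict the product in (5) to the $O(\delta^{-2})$ edges where $J_2$ is supported. Its entries are $O(\delta^2)$. By Hadamard's inequality, its Fredholm series converges uniformly in $\delta$. It therefore suffices to find the limits of the traces of its powers, which are Riemann sums.

Write $\partial_d=d\,\partial+\bar d\,\bar\partial$. At a vertex,
$$J(e,e')=-\tfrac\delta2\,T(e,e')\,(\partial_d+\partial_{d'})\chi+O(\delta^2).$$
As a matrix in the directions, $T$ fixes the columns $1,\bar d$ and the rows $1,d$, because $x(1+\sqrt2)=1$. Contracting $J$ with a row $p+dq$ and a column $u+\bar dv$ therefore gives, to leading order,
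$$-\delta\sum_d(p+dq)\,\partial_d\chi\,(u+\bar dv)=-4\delta\,(pv\,\partial\chi+qu\,\bar\partial\chi).$$

We compute traces on the real form $v=\bar u$. For holomorphic $F$, we have $\int F\,\bar\partial\chi\,dA=-\frac1{2i}\oint F\,dw$. Together with (2), this shows that $G_{ij}J$ acts on holomorphic $u$, in the limit, as $-\mathcal C$, where
$$\mathcal Cu(z)=\oint L(z,w)\,u(w)\frac{dw}i-\oint S(z,w)\,\overline{u(w)\frac{dw}i}.\tag{6}$$
The kernels are those of $Y_j\setminus X_i$. The function $\mathcal Cu$ jumps by $u$ across the contour and satisfies the boundary condition $\bar f=-nf$.

Let $\mathcal H$ be the real Hilbert space of square-integrable holomorphic functions on $\mathbb A$. Let $\mathcal W_X$ consist of those that extend inwards and satisfy this boundary condition on $\partial X$. Let $\mathcal V_j$ consist of those that extend outwards and satisfy it on $\partial Y_j$.

A function in both spaces vanishes, since $\int_\partial|f|^2|dz|=\int_\partial if^2dz=0$. Hence $\mathcal H=\mathcal V_j\oplus\mathcal W_X$. The projection $Q_{X,j}$ onto $\mathcal V_j$ is given by (6), with $z$ outside the contour. Differences of these projections have kernels analytic beyond $\mathbb A$, so they are trace class.

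We have shown that (5) converges to $\Delta(X_1,X_0)$, where
$$\Delta(X',X)=\det{}_{\mathcal H}\big(1+(Q_{X',0}-Q_{X,0})(Q_{X,1}-Q_{X,0})\big).$$
The perturbation has range in $\mathcal V_0$, and on that space the full operator equals $Q_{X',0}Q_{X,1}$. Moreover, $Q_{X,1}:\mathcal V_0\to\mathcal V_1$ has inverse $Q_{X,0}$. Therefore
$$\Delta(X'',X)=\Delta(X'',X')\,\Delta(X',X).\tag{7}$$
It remains to prove that $\Delta(X,\emptyset)=\Psi(X)/\Psi(\emptyset)$.

### 2.5 Evaluation by shrinking $X$

Components of $Y_j\setminus X$ that do not contain $\Gamma$ cancel from this identity, so we discard them. Both sides are continuous under exhaustion by smooth domains of the same connectivity. We may thus assume that all boundaries are smooth.

Define $\Delta^b$ in the same way as $\Delta$, using real harmonic functions and zero boundary values. It also satisfies (7).

In this harmonic setting, take $v\in\mathcal V_0$. Then $f=v-Q_{\emptyset,1}v$ is the harmonic extension of $v$ from $\partial Y_1$. In turn, $Q_{X,0}f$ is the harmonic extension of $f$ from $\partial X$ that vanishes on $\partial Y_0$. Thus $\Delta^b(X,\emptyset)=\det(1-\mathsf H)$, where $\mathsf H$ is the round-trip operator between $X$ and $Y_0\setminus Y_1$ for Brownian motion killed on $\partial Y_0$. Loops making exactly $r$ round trips have mass $\operatorname{tr}(\mathsf H^r)/r$ [Du, §2]. Hence
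$$\Delta^b(X,\emptyset)=e^{-M(X)}.\tag{8}$$

Use the Riemann map of the interior of $\Gamma$ as the coordinate $z$, so that $\Gamma=\{|z|=1\}$. In this coordinate, consider the sets $tX$ for $0<t\le1$. Put $\mathsf N=|z|\,\partial_{|z|}$ and $\mathsf D=Q_{tX,1}-Q_{tX,0}$. We claim that, for both determinants,
$$t\,\partial_t\log\Delta(tX,\emptyset)=\operatorname{tr}(\mathsf N\mathsf D).\tag{9}$$

The range of $\mathsf D$ lies in $\mathcal W_{tX}$. For $s$ near $t$, the dilation $\mathsf Uf(z)=f(tz/s)$ maps this range into $\mathcal W_{sX}$. Therefore
$$(Q_{sX,0}-Q_{tX,0})\,\mathsf D=Q_{sX,0}(1-\mathsf U)\,\mathsf D.$$
As $s\to t$, we have $Q_{sX,0}\to Q_{tX,0}$ in norm, and $(1-\mathsf U)\mathsf D/\log(s/t)\to\mathsf N\mathsf D$ in trace norm. Also $\mathsf DQ_{tX,0}=\mathsf D$, since $\mathsf D$ vanishes on $\mathcal W_{tX}$. With (7), this proves (9).

Write $[F]$ for the value of $F$ in $Y_1\setminus tX$ minus its value in $Y_0\setminus tX$. For a kernel $F$, put
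$$\mathcal R(F)=\operatorname{Re}\frac1{2\pi i}\oint_\Gamma z\,[F](z,z)\,dz.$$
We compute three derivatives.

*Holomorphic determinant.* The antilinear part of (6) has zero real trace. Antisymmetry of $L$ gives $[(2\pi L)^2]=4\pi\,\partial_z[L]$ on the diagonal. So (9) gives
$$t\,\partial_t\log\Delta(tX,\emptyset)=2\operatorname{Re}\oint z\,\partial_z[L]\big|_{w=z}\frac{dz}i=\mathcal R\big((2\pi L)^2\big).$$

*Loop measure.* In the harmonic case, Green's formula gives
$$\mathsf Df=\int_\Gamma\big(f\,\mathsf N_w[g]-[g]\,\mathsf Nf\big)|dw|.$$
So the trace in (9) is the integral of $(\mathsf N_z\mathsf N_w-\mathsf N_z^2)[g]$ along the diagonal. By harmonicity and integration by parts in the angle $\vartheta$, we may replace $\mathsf N_z^2$ by $\partial_{\vartheta_z}\partial_{\vartheta_w}$. The integrand becomes $4\operatorname{Re}(z^2\partial_z\partial_w[g])$. By (8),
$$\tfrac12\,t\,\partial_tM(tX)=\mathcal R(-4\pi\,\partial_z\partial_wg).$$

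*Theta constant.* Let $h$ have fixed constant values on the boundary components, and let $\nu$ be the normal pointing out of $tX$. Hadamard's variational formula and Cauchy's theorem give
$$t\,\partial_t\int|\nabla h|^2=\int_{\partial(tX)}|\nabla h|^2\operatorname{Re}(z\bar\nu)\,|dz|=4\operatorname{Re}\oint_\Gamma z\,(\partial h)^2\frac{dz}i.$$
Consequently
$$t\,\partial_t[\log\theta]=\mathcal R\big(-4\pi^2\langle\partial h\,\partial h\rangle\big).$$

By (3), the first derivative is the sum of the other two. Hence $\Delta(tX,\emptyset)/\Psi(tX)$ does not depend on $t$. We evaluate it as $t\to0$.

First, $M(tX)\to0$, since points are polar.

Second, $\Delta(tX,\emptyset)\to1$. To see this, fix $\lambda\in\mathbb C$ and let $u$ be the difference between the functions $\lambda L(\cdot,w)-\bar\lambda S(\cdot,w)$ of $Y_0\setminus tX$ and of $Y_0$. Since $\int_\partial u^2dz=0$, the real and imaginary parts of $u\sqrt n$ have equal boundary $L^2$ norms. The real part vanishes on $\partial Y_0$. It is bounded on $\partial(tX)$, which has length $O(t)$. Thus $u\to0$ near $\mathbb A$, uniformly in $w$, and $Q_{tX,0}\to Q_{\emptyset,0}$ in trace norm.

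Third, for $Y\in\{Y_0,Y_1\}$,
$$\theta(Y\setminus tX)\sim\sqrt{\pi^{-1}\log(1/t)}\;\theta(Y)\,\theta(\hat{\mathbb C}\setminus X).\tag{10}$$
In the last factor, $h$ is taken modulo integer constants. To prove (10), describe $h$ by its values $\mathbf n$ on the holes of $Y$, its differences $\mathbf n'$ between components of $tX$, and its value $l$ on one such component. Completing the square, its energy is
$$\mathcal E_t(\mathbf n,\mathbf n')+\kappa_t\,\big(l-l_t(\mathbf n,\mathbf n')\big)^2.$$
Here $\kappa_t\sim2\pi/\log(1/t)$ is the capacity of $tX$ in $Y$. The form $\mathcal E_t$ tends to the sum of the energy forms of $Y$ and $\hat{\mathbb C}\setminus X$: a logarithmic cutoff gives the upper bound, and lower semicontinuity gives the lower bound. The sum over $l$ is asymptotic to $\sqrt{2/\kappa_t}$, uniformly in $l_t$. This proves (10).

Thus $\Psi(tX)\to\Psi(\emptyset)$, and Theorem 4 follows. ∎

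## 3. Reaching the boundary

Let $\phi_E$ be the critical FK-Ising measure on the graph $E$, with free boundary conditions. We use the RSW bounds of [DHN]. They imply that, for some $\alpha>0$, an annulus of radius ratio $\varepsilon\le\frac12$ has an open crossing with probability at most $\varepsilon^\alpha$, under any boundary conditions.

**Lemma 5.** $\;1\le R(A;E',E)\le\phi_E(A\not\leftrightarrow E\setminus E')^{-1}$.

*Proof.* The high-temperature expansion gives
$$\phi_E(A\text{ closed})=(1-x)^{|A|}\,Z(E\setminus A)/Z(E).$$
Hence $R=\phi_{E'}(A\text{ closed})/\phi_E(A\text{ closed})$, which is at least $1$ by monotonicity.

For the upper bound, reveal the open clusters of the endpoints of the edges in $E\setminus E'$. If they do not touch $A$, the remaining edges have law $\phi_{E''}$ for some $A\subset E''\subset E'$. Now use $\phi_{E''}(A\text{ closed})\ge\phi_{E'}(A\text{ closed})$. ∎

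The following standard fact lets us apply RSW near prime ends.

**(W)** Given $r,\varepsilon>0$, there are $s,\eta>0$ with the following property for small $\delta$. For each marked point $a$, some Euclidean disc $B(p,s)$ meets $\Omega_\delta$ in a component $\Sigma$ lying within distance $r$ of $a$. Every path from distance $\eta$ to distance $r$ from $a$ crosses $\{\varepsilon s<|z-p|<s\}$ inside $\Sigma$.

Indeed, by Beurling's estimate, connected sets of small Euclidean diameter have small conformal images. This fixes $s$. For small $\eta$, Wolff's lemma gives a crosscut around $a$, between distances $\eta$ and $\sqrt\eta$, of Euclidean length less than $\varepsilon s$. Take $p$ on that crosscut.

For a family $\zeta$ of lattice curves, let $\bar\zeta$ consist of its edges and of all edges at vertices where it does not follow the pairing rule. Given that the curves $\zeta$ occur, the rest of $\omega$ follows the model on $\Omega_\delta\setminus\bar\zeta$.

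We discretize a tube system $U$ by replacing its crosscuts with converging simple lattice paths. Let $C_\delta(U)$ be the partition function of $U_\delta$ with its marked edges, divided by $Z(U_\delta)$. Define $C_\delta(\Omega)$ likewise.

**Proposition 6.** *Let $f$ be bounded, continuous, and supported on systems $\gamma$ at distance at least $r>0$ from $\Omega\setminus U$. Then*
$$\mathbb Ef(\gamma^\delta)=\frac{C_\delta(U)}{C_\delta(\Omega)\,\theta(\Omega)^{1/2}\prod_jH_{U_j}^{1/2}}\Big(\int f(\gamma)\,\theta(\Omega\setminus\gamma)^{1/2}\mu_\Omega(d\gamma)+o(1)\Big).$$

*Proof.* Comparing weights gives the exact identity
$$\mathbb E_{\Omega_\delta}f=\frac{C_\delta(U)}{C_\delta(\Omega)}\;\mathbb E_{U_\delta}\Big[\frac{f(\gamma^\delta)}{R(\bar\gamma^\delta;U_\delta,\Omega_\delta)}\Big].$$
By [CDHKS], a chordal interface in a simply connected domain converges to SLE₃ after uniformization, for any turning rule. Radó's theorem transfers this to our metric. So the interfaces in $U_\delta$ converge to independent SLE₃ curves.

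Now $1/R\le1$ and $\theta(U)=\theta(U\setminus\gamma)=1$. It therefore suffices to show
$$R(\bar\gamma^\delta;U_\delta,\Omega_\delta)\to\varrho(\gamma;U,\Omega)\tag{11}$$
whenever deterministic $\gamma^\delta$ converge to crosscuts $\gamma$ of the tubes.

Remove from each curve of $\gamma$ two end pieces lying within distance $\eta$ of the marked points. Call the remaining arcs $A^\eta$, and let $A_\delta^\eta\subset\bar\gamma^\delta$ correspond to them. Then
$$R(\bar\gamma^\delta;U_\delta,\Omega_\delta)=R(A_\delta^\eta;U_\delta,\Omega_\delta)\;R(\bar\gamma^\delta\setminus A_\delta^\eta;\,U_\delta\setminus A_\delta^\eta,\,\Omega_\delta\setminus A_\delta^\eta).$$
The first factor tends to $\varrho(A^\eta;U,\Omega)$ by Theorem 4. By Lemma 5 and (W), the second lies between $1$ and $(1-2k\varepsilon^\alpha)^{-1}$, where $\varepsilon\to0$ as $\eta\to0$.

Finally, let $A^\eta$ increase to $\gamma$. The loop masses converge monotonically. Each energy in $\theta(\Omega\setminus A^\eta)$ increases. It tends to infinity unless every arc carries the same integer as the boundary components at both of its ends. In that remaining case, it tends to the corresponding energy in $\Omega\setminus\gamma$. Dominated convergence gives $\theta(\Omega\setminus A^\eta)\to\theta(\Omega\setminus\gamma)$, and the same argument applies in $U$. This proves (11). ∎

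To compare different tube systems, we need the effect of a rough boundary to factor over the marked points. Write $\sim$ when a ratio tends to $1$ as $\delta\to0$.

**Lemma 7.** *There are numbers $N_\delta(a_i)>0$ such that, for every tube $U$ joining marked points $a$ and $b$,*
$$C_\delta(U)\sim N_\delta(a)\,N_\delta(b)\,H_U(a,b)^{1/2}.$$

*Proof.* For simply connected $U$ with boundary points $p,q$, put $\hat C(U;p,q)=C_\delta(U;p,q)/H_U(p,q)^{1/2}$. Call a point *flat* if the lattice domain is a horizontal half-plane in a fixed Euclidean neighbourhood of it. At flat points, use the Euclidean chart. We have two rules.

1. If $U'$ is a tube in $(U;p,q)$, then $\hat C(U';p,q)\sim\hat C(U;p,q)$. This follows from Proposition 6 in the simply connected domain $U$, where the left side converges by [CDHKS].
2. If $q,q'$ are flat and $p$ is arbitrary, then $\hat C(U;p,q)\sim\hat C(U;p,q')$. This is the convergence of Smirnov's observable at flat points [CS, CI]; see [Iz, Theorem 2.1 and (2.5)].

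We can create a flat point near any boundary point by cutting a *notch* along a small crosscut that contains a horizontal segment.

Suppose $U$ and $V$ agree near $a$ and have flat points $q$ and $q'$ respectively. Take a common simply connected neighbourhood $B$ of $a$, and cut in it a notch, away from $a$, with flat point $q''$. Denote notched domains by a star. The rules give
$$\hat C(U;a,q)\sim\hat C(U^*;a,q)\sim\hat C(U^*;a,q'')\sim\hat C(B^*;a,q''),$$
and likewise for $(V,q')$. Thus $\hat C(U;a,q)\sim\beta_\delta(a)$, where $\beta_\delta(a)$ depends only on the lattice domains near $a$. By lattice symmetry, all flat points have the same factor $\beta_\delta^0$.

Now notch $U$ to create a flat point $b'$, and flat points $a_-,a_+$ close to $a$ on either side. Up to a constant, $C_\delta(p,q)$ is a boundary spin correlation for the free Ising model on the graph $U^*_\delta$. For four boundary points in cyclic order, the Pfaffian formula [GBK] and Griffiths' inequality give
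$$C_{12}C_{34}-C_{13}C_{24}+C_{14}C_{23}=C_{1234}\ge C_{12}C_{34}.$$
Hence $C_\delta(p,b)/C_\delta(p,b')$ is monotone as $p$ moves from $a_-$ to $a_+$; compare [Li2].

Apply the previous paragraph to the five correlations that involve a flat point. All limit points of
$$\hat C(U;a,b)\,\frac{\beta_\delta^0}{\beta_\delta(a)\,\beta_\delta(b)}$$
then lie between the two numbers
$$\Big(\frac{H_{U^*}(a_\pm,b)\,H_{U^*}(a,b')}{H_{U^*}(a_\pm,b')\,H_{U^*}(a,b)}\Big)^{1/2}.$$
These cross-ratios tend to $1$ as the two notches shrink to $a$. Take $N_\delta=\beta_\delta/\sqrt{\beta_\delta^0}$. ∎

## 4. A priori estimates

We use the following form of spin monotonicity.

**(D)** Let $\Sigma\subset\Lambda$ be sets of faces. If every boundary spin of $\Sigma$ lying in $\Lambda$ is $+$, then the measure in $\Sigma$ dominates the restriction of the measure in $\Lambda$ with minus boundary conditions.

By RSW and the Edwards–Sokal coupling, plus crossings of bulk rectangles have probability bounded below under any boundary conditions. Likewise, after decreasing $\alpha$, an annulus of ratio $\varepsilon$ contains a plus circuit with probability at least $1-\varepsilon^\alpha$.

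We also use the main theorem of [BH]. In a Jordan domain with plus boundary conditions, the leftmost Ising loops converge to nested CLE₃. Moreover, with probability tending to one, every macroscopic closed edge-simple path with $+$ on its left and $-$ on its right is uniformly close, as an oriented loop, to a leftmost loop.

This implies convergence for our pairing rule as well. Couple the leftmost loops so that they converge. An Euler tour of a macroscopic component of $\omega$ is close to a CLE loop $\ell$. Since CLE loops are disjoint, every macroscopic loop in that component is also close to $\ell$, with the same orientation. The winding numbers about a point inside $\ell$ add up to $\pm1$. So every decomposition of the component has exactly one macroscopic loop.

**Lemma 8.** *The laws of $(\gamma^\delta,\mathcal L^\delta)$ are tight. In every subsequential limit, the curves and loops are simple and pairwise disjoint. They meet $\partial\Omega$ only at the endpoints of the interfaces.*

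*Proof.* We treat three regions.

*Marked points.* Fix a small $r$ and take $\Sigma,\eta$ from (W) at $a_i$. Explore the interface from $a_i$ until it reaches distance $2r$. Consider the unexplored faces of $\Sigma$ on its left. Their boundary spins inside the Euclidean disc all have the same sign. By (D), a circuit of that sign blocks all crossings of the annulus in this part, except with probability $\varepsilon^\alpha$. The same holds on the right.

Thus, with probability at least $1-2\varepsilon^\alpha$, no further piece of any curve joins distance $\eta$ to distance $r$ from $a_i$.

*Other boundary points.* We compare with Dobrushin conditions, as in [BPW]. Let $V$ be a small half-disc, bounded by a crosscut $J$ and a boundary arc $I$ without marked points. Choose local spins equal to $+$ on $I$. A curve entering through $J$ has a chain of minus faces along one side, consecutive faces sharing at least a vertex.

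By monotonicity, such a chain is most likely when all spins on $J$ are minus. In that case, it lies on the minus side of the extremal Dobrushin interface. This interface converges to SLE₃, which avoids every compact subarc $I'$ of the interior of $I$. So the probability that a curve from $J$ comes within $\eta$ of $I'$ tends to zero as $\delta\to0$ and then $\eta\to0$.

*The bulk.* Let $B$ be a square with $2B\subset\Omega$. Let $Z(\tau,\xi)$ be the partition function of $2B\setminus B$, with inner spins $\tau$ and outer spins $\xi$. It is log-supermodular, being a marginal of a ferromagnetic weight. Hence
$$\frac{Z(\tau,\xi)\,Z(\tau',-)}{Z(\tau,-)\,Z(\tau',\xi)}\le\frac{Z(+,+)\,Z(-,-)}{Z(+,-)\,Z(-,+)}.$$
The right side is bounded by RSW, since $Z(+,-)/Z(+,+)$ is the wired FK probability of no crossing. So the law of $\omega\cap B$ is at most a constant times its law in $2B$ with constant boundary spins.

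In the latter model, the loops converge to a locally finite family of disjoint simple loops. Fix $r>0$ and a compact set $\mathcal K\subset\Omega$. It follows that the probability of four crossings of some annulus with radii $\eta,r$, centred in $\mathcal K$, tends to zero as $\delta\to0$ and then $\eta\to0$.

*Conclusion.* The two boundary estimates confine all curves of diameter at least $r$ to a compact subset of $\Omega$, apart from small end pieces, with arbitrarily high probability. The bulk estimate bounds the total number of pieces of diameter $r$ needed to traverse them. Tightness follows from the criterion of [AB]. A double point, or a contact between limiting curves, would produce four crossings for every $\eta$. The boundary estimates exclude all other contacts with $\partial\Omega$. ∎

**Lemma 9.** *Fix a compact set $\mathcal K$ and $r>0$. In a large disc with plus boundary conditions, the number of loops in $\mathcal K$ of diameter at least $r$ has an exponential tail. The bound is uniform in small $\delta$ and in the radius of the disc.*

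*Proof.* Each such loop crosses one of finitely many fixed rectangles. Reveal the left-right crossings of one rectangle $\Pi$ from bottom to top. The spins along the upper side of the latest crossing are constant, say $+$. Apply (D) with $\Lambda$ a taller rectangle of the same width. With conditional probability bounded below, a plus path joins that crossing to the top of $\Pi$. There is then no further crossing. ∎

## 5. Proofs of the main theorems

### Proof of Theorem 1

By Lemma 7, the prefactor in Proposition 6 is asymptotic to
$$c_\delta=\frac{\prod_iN_\delta(a_i)}{C_\delta(\Omega)\,\theta(\Omega)^{1/2}},$$
which does not depend on the tube system.

Let $\mathbb P$ be a subsequential limit, as provided by Lemma 8. Apply Proposition 6 to one $f\ge0$ with positive integral. It shows that $c_\delta$ has a finite limit $c_0$ along this subsequence. Applying it to all $f$ gives
$$\mathbb P(d\gamma)=c_0\,\theta(\Omega\setminus\gamma)^{1/2}\mu_\Omega(d\gamma)$$
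on the configurations inside any given tube system.

Both measures are carried by systems of disjoint crosscuts. Countably many tube systems cover all of these, so the identity holds everywhere. Since $\mathbb P$ has mass one, $0<\mathcal Z<\infty$ and $c_0=1/\mathcal Z$. The limit is therefore unique. Conformal invariance follows from (1), since the chart factors at the marked points cancel on normalization. ∎

### Proof of Theorem 2

Given $\gamma^\delta$, the remaining edges follow the model without marked points on $O_\delta=\Omega_\delta\setminus\bar\gamma^\delta$. Let $\sigma_i$ be its spin on hole $i$, relative to the outer boundary. Fixing the boundary spins means conditioning on the event with indicator
$$\prod_i\tfrac12\big(1+s_i(\gamma^\delta)\,\sigma_i\big).$$
Its probability has a positive limit, because the ratios of partition functions for different prescriptions have finite limits [CHI, Theorem 1.3]. The signs $s_i$ are locally constant in $\gamma$. By Theorem 1, it therefore suffices to prove
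$$\mathbb E_{O_\delta}\prod_{i\in I}\sigma_i\to\big(\theta_I(O)/\theta(O)\big)^{1/2}\tag{12}$$
whenever $O_\delta$ approximates $O$.

Both sides factor over the components of $O$, so assume that $O$ is connected. Restore the global spin-flip symmetry, and add the outer boundary to $I$ if needed to make $|I|$ even. Choose disjoint half-discs $V_i$ at the boundary components $i\in I$, bounded by crosscuts $J_i$. Choose points $v_i\in V_i$.

Given the spins outside $V_i$, the expectation of $\sigma_i\sigma_{v_i}$ lies between the Dobrushin and plus expectations of $\sigma_{v_i}$ in $V_i$. Their ratio converges to $\cos(\pi\,\mathrm{hm}_{V_i}(v_i,J_i))$ [CI, CHI]. Hence, as $\delta\to0$ and then each $v_i$ approaches the middle of its boundary arc,
$$\frac{\mathbb E\prod_{i\in I}\sigma_{v_i}}{\prod_{i\in I}\mathbb E_{V_i}^+\sigma_{v_i}}=\mathbb E\prod_{i\in I}\sigma_i+o(1).$$

By [CHI, Theorems 1.1 and 1.3] and [BIVW, Theorem 1.1], the square of the left side converges, as $\delta\to0$, to
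$$\frac{\big\langle\prod_{i\in I}:\!\cos\big(\Phi(v_i)/\sqrt2+\pi h(v_i)\big)\!:\big\rangle}{\prod_{i\in I}\operatorname{crad}(v_i,V_i)^{-1/4}}.$$
Here $\Phi$ is a Gaussian free field in $O$ with covariance $2\pi g$, independent of $h$. As the $v_i$ approach the boundary, the mutual Green functions vanish, and the self-interaction factors cancel the denominator. The expression tends to $\langle\prod_{i\in I}(-1)^{h(i)}\rangle=\theta_I/\theta$. The left side of (12) is nonnegative by Griffiths' inequality, so (12) follows. ∎

### Proof of Theorem 3

By Theorem 1 and Lemma 8, it suffices to identify the limit of the loops lying in compact subsets of $O$, whenever $O_\delta$ approximates an admissible set $O$.

Let $\mathbb D_s$ be a large disc of radius $s$. For distinct lattice loops $\ell=(\ell_1,\dots,\ell_n)$ in a compact subset of $O$,
$$\mathbb P_{O_\delta}(\ell\text{ occur})=R(\bar\ell;O_\delta,\mathbb D_{s,\delta})\;\mathbb P_{\mathbb D_{s,\delta}}(\ell\text{ occur}).$$
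The factor $R$ is bounded, uniformly in $n$, by Lemma 5 and RSW. By Theorem 4, it converges whenever the loops converge to disjoint simple loops.

By [BH] and Lemma 9, the factorial moment measures therefore converge, on loops of diameter bounded below, to
$$\nu_O^n(d\ell)=\varrho(\ell_1\cup\dots\cup\ell_n;O,\mathbb D_s)\,\nu^n_{\mathbb D_s}(d\ell).\tag{13}$$
Here $\nu_{\mathbb D_s}^n$ is the factorial moment measure of nested CLE₃. Lemma 9 bounds these moments by $\mathrm{const}^n\,n!$. They thus determine the limiting law, which proves convergence.

It remains to rewrite (13). We use three known results.

- $m_{\mathbb D_s}(\ell,\mathbb D_s\setminus O)-\log\log s$ converges as $s\to\infty$ to the normalized loop mass $\Lambda^*(\ell,O^c)$ [FL].
- Nested CLE₃ in $\mathbb D_s$ converges to whole-plane CLE₃ [KW]. The intensity of the latter is a constant times $\mu^\circ_{\mathbb C}$ [ACSW].
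- $\mu_O^\circ(d\ell)=\mathbf 1_{\ell\subset O}\,e^{\Lambda^*(\ell,O^c)/4}\mu_{\mathbb C}^\circ(d\ell)$, and this family is conformally invariant [Zh].

Take $n=1$ in (13) and let $s\to\infty$. The intensities converge by Lemma 9, and $\varrho\ge1$. By (10), $\theta(\mathbb D_s\setminus\ell)\sim\sqrt{\pi^{-1}\log s}$, which cancels the divergence of the loop mass. Dominated convergence in $\nu^1_{\mathbb D_s}=\varrho^{-1}\nu^1_O$ gives
$$\nu_O^1(d\ell)=c\,\big(\theta(O\setminus\ell)/\theta(O)\big)^{1/2}\mu_O^\circ(d\ell).$$

On the lattice, given $n-1$ loops, the others follow the model on their complement. This identity passes to the limit for test functions supported on products of disjoint compact neighbourhoods. Indeed, the conditional intensity is bounded there, and it converges by (13). Hence
$$\nu_O^n(d\ell_1\cdots d\ell_n)=\nu_O^{n-1}(d\ell_1\cdots d\ell_{n-1})\;\nu^1_{O\setminus(\ell_1\cup\dots\cup\ell_{n-1})}(d\ell_n).$$
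The theta factors telescope to the stated formula, each factor of which is conformally invariant. ∎
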